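\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{testlemma}[theorem]{Test Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}
\def\Pf{\smallskip\goodbreak{\sl Proof. }}
\def\fine{\hfill$\blacksquare$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\bV}{\mathbf V}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ko}{\kappa(\omega)}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dom}{Dom}

\begin{document}
\title{\sc Absolutely Indecomposable Banach Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Call an infinite-dimensional Banach space {\sl absolutely indecomposable} if there is no generic extension of the universe in which its completion splits into two infinite-dimensional closed subspaces. We prove in ZFC that such spaces exist in every infinite density, also beyond the first $\omega$-Erd\H{o}s cardinal $\ko$, where the known constructions of absolutely indecomposable modules stop. We also determine their subspaces: a Banach space embeds into an absolutely indecomposable one if and only if it does not contain $c_0$. The cardinal $\ko$ governs a stronger property. A space of density $\la$ on which, in every generic extension, every operator is a scalar plus a compact operator exists if and only if $\la<\ko$. All three results come from one construction, which realizes an algebra of measures as a Calkin algebra and uses finite-dimensional extension properties in place of primes.
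\end{abstract}

\section{Introduction}

An object with few symmetries is often built by listing the unwanted maps and defeating them one at a time. Forcing may then add maps which were not on the list. Nadel \cite{N} asked how large an abelian group can be if its rigidity, or its indecomposability, is to survive this. Eklof and Shelah \cite{ES} found a barrier: a module of size at least the first $\omega$-Erd\H{o}s cardinal $\ko$ over a countable ring acquires a non-scalar endomorphism in some generic extension. G\"obel and Shelah \cite{GS} showed that the barrier is sharp. In each infinite cardinality below $\ko$ they obtained abelian groups whose endomorphism ring is $\mathbb Z$ in all generic extensions; see also Fuchs, G\"obel \cite{FG}. As they point out, the barrier concerns endomorphisms and not idempotents, and they leave open whether absolute indecomposability ends at $\ko$ as well.

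We settle both questions for Banach spaces, and it turns out that the two bounds are different. An infinite-dimensional Banach space is {\em indecomposable} if each projection on it has finite rank or finite corank. In a generic extension a Banach space of the ground model is replaced by its completion, and a property is {\em absolute} if it holds in all generic extensions. We will show the following.
\begin{enumerate}
\item There are absolutely indecomposable Banach spaces of every infinite density (Corollary~\ref{indec}).
\item There is a space of infinite density $\la$ on which absolutely every operator is a scalar plus a compact operator if and only if $\la<\ko$ (Corollary~\ref{kappaomega}).
\item An infinite-dimensional Banach space embeds into an absolutely indecomposable space if and only if it does not contain $c_0$. In that case the embedding can be isometric and the density need not grow (Theorem~\ref{embed}).
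\end{enumerate}
The proof of (i) depends on the boundedness of operators, and we make no claim about the question for discrete abelian groups.

The first indecomposable Banach space is due to Gowers and Maurey \cite{GM1}, and the first space with the scalar-plus-compact property to Argyros and Haydon \cite{AH}. Both are separable. Hereditarily indecomposable spaces have density at most $2^{\aleph_0}$, see \cite{AT}, and Argyros asked whether the densities of indecomposable spaces are bounded at all. Koszmider, Shelah and \'Swi\c{e}tek \cite{KSS}, building on \cite{K}, answered this negatively under the generalized continuum hypothesis. Their spaces have the form $C(K)$, so they decompose once their density is collapsed. As for subspaces, every separable reflexive space embeds into a separable indecomposable space by Argyros, Raikoftsalis \cite{AR}. Koszmider and Silber \cite{KS} embed every space of density at most $2^{\aleph_0}$ without the quotient $\ell_\infty$ into an indecomposable $C(K)$, which is necessarily non-separable. Whether $c_0$ is the only obstruction in the separable setting was asked in \cite{AH,AR}. Thus, if we forget about absoluteness, (i) answers the question of Argyros in ZFC, and the separable case of (iii) answers the last question.

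We follow the plan of \cite{GS}: take a combinatorial object whose rigidity is absolute and encode it with the help of countably many primes. Our object is just an ordinal with a colouring of its finite subsets. Above $\ko$ it will have self-embeddings in some extension, and we do not try to remove them. Instead we show that the Calkin algebra of our space is exactly the algebra of measures on these embeddings, and that well-foundedness prevents this algebra from having non-trivial idempotents. The r\^ole of divisibility by a prime is played by the extendability of operators from $\ell_1^N$ to $\ell_\infty^{2^N}$ with a given constant.

Several of the tools are borrowed. Extensions are adjoined by pushouts as in Bourgain, Pisier \cite{BP}; see Lopez-Abad \cite{L} for the non-separable version. The independence of our primes rests on an inequality of the type of Kwapie\'n and Sch\"utt \cite{KwS}. The coding of special sequences goes back to Maurey, Rosenthal \cite{MR} and \cite{GM1}, and spaces whose operators come from a prescribed semigroup of increasing maps were first built in \cite{GM2}. The partition arguments are in the style of Silver \cite{Si}, and the boundedness argument of the last section is in the style of Bourgain \cite{B}. We do not use any known indecomposable space.

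All Banach spaces are real, and operators are bounded and written on the left. We write $\mathcal L(X)$ and $\mathcal K(X)$ for the algebras of all and of compact operators on $X$, and $\bV$ for the given universe. Passing to completions in a generic extension respects $\ell_1$-sums, subspaces and quotients.

\section{Valuated ordinals, their measure algebras and the cardinal $\boldsymbol{\ko}$}

A set is {\em homogeneous} for $f:[\kappa]^{<\omega}\to2$ if the value of $f$ on its finite subsets depends only on their size. The cardinal $\ko$ is the least $\kappa$ such that each such $f$ has an infinite homogeneous set. If there is none, we read $\la<\ko$ as true. If $\ko$ exists, it is inaccessible and has the same property for fewer than $\ko$ colours. Hence in a structure for a countable language every sequence of $\ko$ distinct elements has an infinite subsequence of indiscernibles; see \cite[\S\S 7, 9]{Ka}.

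A {\em valuated ordinal} is an infinite ordinal $\la$ with a map $v:[\la]^{<\omega}\to\omega$. For finite $s\subseteq\la$ let $\Emb(s)$ be the set of strictly increasing maps $\sigma:s\to\la$ with $v(\sigma t)=v(t)$ for all $t\subseteq s$. These {\em embeddings} are closed under restriction, composition and inversion. Let $M=M(\la,v)$ consist of all families $\mu=(\mu_s:s\in[\la]^{<\omega})$ with $\mu_s\in\ell_1(\Emb(s))$ such that $\|\mu\|=\sup_s\|\mu_s\|<\infty$ and
\begin{equation}\label{coh}
\mu_s(\sigma)=\sum\{\mu_t(\tau):\ \tau\in\Emb(t),\ \tau|s=\sigma\}\qquad(s\subseteq t).
\end{equation}
Note that $\|\mu_s\|$ increases with $s$. Under the convolution
$$(\mu\nu)_s(\sigma)=\sum\{\mu_{\rho s}(\tau)\,\nu_s(\rho):\ \rho\in\Emb(s),\ \tau\in\Emb(\rho s),\ \tau\rho=\sigma\}$$
$M$ is a Banach algebra. Its unit is the family of point masses at the identity maps. We say that $\sigma\in\Emb(s)$ {\em occurs} in $\mu$ if $\mu_s(\sigma)\ne0$. By (\ref{coh}), if only identity maps occur in $\mu$, then $\mu$ is a scalar. Moreover, a map occurring in $\mu$ can be extended to any larger finite domain so that it still occurs in $\mu$. It follows that
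\begin{equation}\label{up}
\sigma(\alpha)\ge\alpha\quad\text{whenever $\sigma$ occurs in some $\mu\in M$ and $\alpha\in\Dom\sigma$.}
\end{equation}
Indeed, otherwise successive extensions of $\sigma$ would give an infinite descending sequence $\alpha>\sigma(\alpha)>\sigma^2(\alpha)>\dots$.

The algebra $M$ may grow in a generic extension, but the next theorem limits this.

\begin{theorem}\label{ordinals}
\begin{enumerate}
\item For any valuated ordinal the only idempotents of $M(\la,v)$ are $0$ and $1$.
\item For any infinite cardinal $\la<\ko$ there is a valuation $v$ such that $M(\la,v)=\R$ in every generic extension.
\end{enumerate}
\end{theorem}

\Pf (i) Let $t\subseteq\la$ be finite and $\mu\in M$. For $s\supseteq t$ let $\mu^t_s$ be the restriction of $\mu_s$ to the maps fixing $t$ pointwise. With (\ref{coh}) this determines $\mu^t\in M$. By (\ref{up}) a composite of two occurring maps fixes $t$ only if both do, so $\mu\mapsto\mu^t$ is a unital homomorphism. We have $(\mu^t)^u=\mu^{t\cup u}$ and $\|\mu\|=\|\mu^t\|+\|\mu-\mu^t\|$, hence $\|\mu^t-\mu^u\|=\|\mu^t\|-\|\mu^u\|$ for $t\subseteq u$. So for any $J\subseteq\la$ the net $(\mu^t:t\in[J]^{<\omega})$ converges in norm to some $\mu^J$. Again $\mu\mapsto\mu^J$ is a unital homomorphism, and $(\mu^J)^t=\mu^{J\cup t}$. In particular $\mu^\la$ is a scalar.

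We claim that $\mu^\la=1$ for each idempotent $\mu\ne0$. This proves (i), because it cannot hold for both $\mu$ and $1-\mu$. Non-zero idempotents have norm at least $1$, so $\mu^J\ne0$ if and only if $\mu^t\ne0$ for all finite $t\subseteq J$. By Zorn's lemma there is a maximal $J$ with $\nu=\mu^J\ne0$. Then $\nu^{\{\beta\}}$ equals $\nu$ for $\beta\in J$ and $0$ for $\beta\notin J$. Thus a map occurring in $\nu$ fixes a point $\beta$ of its domain if and only if $\beta\in J$.

Suppose that $\alpha\in\la\setminus J$. Choose $\sigma$ occurring in $\nu$ with $\alpha\in\Dom\sigma$ and $\beta=\sigma(\alpha)$ minimal. Since $\nu=\nu\nu$, we have $\sigma=\tau\rho$ with $\tau,\rho$ occurring in $\nu$. Now $\beta=\tau\rho(\alpha)\ge\rho(\alpha)\ge\beta$, so $\tau$ fixes $\beta$ and $\beta\in J$. Extend $\sigma$ to a map which occurs in $\nu$ and is defined at $\beta$. It sends both $\alpha$ and $\beta\ne\alpha$ to $\beta$, which is impossible. Hence $J=\la$, and the claim follows.

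(ii) Take $f:[\la]^{<\omega}\to2$ without an infinite homogeneous set. For $\alpha_0<\dots<\alpha_{k+1}$ $(k\ge0)$ put $f'(\{\alpha_0,\dots,\alpha_{k+1}\})=1$ if
$$f(t\cup\{\alpha_0,\dots,\alpha_k\})=f(t\cup\{\alpha_1,\dots,\alpha_{k+1}\})\quad\text{for all finite }t\subseteq\alpha_0.$$
Put $f'=0$ in all other cases and let $v=f+2f'$. Call an increasing sequence {\em good} if $f'=1$ on each set of two or more consecutive terms. An infinite good sequence is homogeneous for $f$. Indeed, in a finite set of its terms which is not an initial segment we can shift the last run of consecutive terms one step down without changing $f$, and repeating this we reach an initial segment. So the tree of finite good sequences is well-founded. It has a rank function and therefore stays well-founded in every generic extension.

Suppose that in some extension $\mu\in M$ is not a scalar. Let $\alpha_0$ be the least ordinal moved by a map $\sigma_0$ occurring in $\mu$. Choose maps $\sigma_0\subseteq\sigma_1\subseteq\dots$ occurring in $\mu$ with $\alpha_i\in\Dom\sigma_i$, where $\alpha_{i+1}=\sigma_i(\alpha_i)$. The $\alpha_i$ increase strictly. For finite $t\subseteq\alpha_0$ some extension of $\sigma_k$ to $t$ occurs in $\mu$, and it fixes $t$ by the choice of $\alpha_0$. Hence $f'(\{\alpha_0,\dots,\alpha_{k+1}\})=1$. The $\sigma_i$ preserve $f'$, so $(\alpha_i)$ is an infinite good sequence, a contradiction. \fine

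The barrier of \cite{ES} has the following form for Banach spaces.

\begin{theorem}\label{barrier}
If $X$ has density at least $\ko$, then in some generic extension there is a linear isometry of $X$ into itself which is not a scalar plus a compact operator.
\end{theorem}

\Pf By Riesz's lemma choose unit vectors $x_\alpha$ $(\alpha<\ko)$, each at distance at least $1/2$ from the span of the earlier ones. View $X$ as a structure with its $\mathbb Q$-vector space operations, the predicates $\|x\|<\rho$ $(\rho\in\mathbb Q)$ and the relation $\{(x_\alpha,x_\beta):\alpha<\beta\}$. In the game $\mathcal G(\alpha,\beta)$ players I and II choose $a_0,b_0,a_1,b_1,\dots\in X$ in turn. Player II loses if for some $k$ the tuples $(x_\alpha,a_0,\dots,a_k)$ and $(x_\beta,b_0,\dots,b_k)$ have different quantifier-free types. This game is closed, hence determined.

Suppose that I has a winning strategy for all $\alpha<\beta$. Add functions to the structure which compute his move $a_k$ from $x_\alpha,x_\beta,b_0,\dots,b_{k-1}$, and take indiscernibles $x_{\alpha_0},x_{\alpha_1},\dots$ for the expansion. The shift $x_{\alpha_i}\mapsto x_{\alpha_{i+1}}$ extends to a self-embedding $h$ of the substructure they generate. Then II defeats the strategy in $\mathcal G(\alpha_0,\alpha_1)$ by playing $b_k=h(a_k)$, a contradiction.

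So II has a winning strategy in some $\mathcal G(\alpha,\beta)$ with $\alpha<\beta$. Make the set $X$ countable by forcing and play this strategy against an enumeration of it. The map $a_k\mapsto b_k$ extends to a linear isometry $T$ of the completion, and $T^kx_\alpha=x_{\gamma_k}$ with $\gamma_0<\gamma_1<\dots$. For any scalar $c$ the vectors $(T-c)x_{\gamma_k}=x_{\gamma_{k+1}}-cx_{\gamma_k}$ have mutual distances at least $1/2$. So $T-c$ is not compact. \fine

\section{The main construction}

We fix the constants
$$n=10^5,\qquad\eps=n^{-4},\qquad\delta=1/20,$$
and begin with the primes. Put $N_0=d_0=2$ and for $j\ge1$
$$p_j=N_{j-1},\quad\Lambda_j=d_{j-1}/\eps,\quad d_j=\Lambda_j^{p_j},\quad N_j=5^{d_j^2},\quad W_j=\ell_{p_j}^{d_j}(\ell_\infty^{d_j}).$$
Let $C_j=\ell_\infty(\Omega_j)$ with $\Omega_j=\{-1,1\}^{N_j}$. The coordinate functions $r_1,\dots,r_{N_j}\in C_j$ are isometrically equivalent to the unit vectors of $\ell_1^{N_j}$. For an $N_j$-tuple $y=(y_b)$ in a finite-dimensional normed space $W$ let
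$$|y|_j=\min\{\|V\|:\ V:C_j\to W,\ Vr_b=y_b/\Lambda_j\text{ for all }b\}.$$
This is a norm on $W^{N_j}$. The next lemma says that $W_j$ behaves like $\mathbb Z$ localized at the $j$-th prime: division by any other prime is cheap, and division by this one is not.

\begin{lemma}\label{primes}
\begin{enumerate}
\item If $y$ is an $N_i$-tuple in the unit ball of $W_j$, then $|y|_i\le\eps$ for $i\ne j$, and $|y|_i\le1$ for $i=j$.
\item There is an $N_j$-tuple $y^j$ in the unit ball of $W_j$ with $|y^j|_j\ge1/6$.
\end{enumerate}
\end{lemma}

\Pf Write $p=p_j$, $d=d_j$ and view the elements of $W_j$ as matrices with rows in $\ell_\infty^d$.

(i) Let $t_a$ be the largest norm of the $a$-th row of one of the $y_b$. Then $\sum_at_a^p\le\min(N_i,d)$. Extending each matrix entry by the Hahn--Banach theorem we get $V:C_i\to W_j$ with $Vr_b=y_b$ and $\|V\|\le\min(N_i,d)^{1/p}$. This is at most $\Lambda_j$ if $i=j$, at most $p^{1/p}\le2\le\eps\Lambda_i$ if $i<j$, and at most $d\le\eps\Lambda_i$ if $i>j$.

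(ii) By the usual volume estimate the ball of $W_j$ has a $\frac12$-net $y^j=(y_b)$ indexed by $b\le N_j$. Suppose that $Vr_b=y_b$ for all $b$. Then $V^*:\ell_{p'}^d(\ell_1^d)\to\ell_1(\Omega_j)$, where $1/p+1/p'=1$, satisfies $\|V^*z\|\ge\max_b|z(y_b)|\ge\|z\|/2$. Let $\xi_{al}$ $(a,l\le d)$ be independent random matrices, with $\xi_{al}$ uniformly distributed on the $2d$ signed matrix units of row $a$. We claim that
\begin{equation}\label{ks}
\Ex\Big\|\sum_aV^*\xi_{a1}\Big\|\ge\frac1d\sum_a\Ex\Big\|\sum_lV^*\xi_{al}\Big\|.
\end{equation}
It is enough to check this at each point of $\Omega_j$. There the $V^*\xi_{al}$ are symmetric real random variables with real characteristic functions $\phi_a$. For such a variable $\xi$ with characteristic function $\phi$ we have $\Ex|\xi|=\frac2\pi\int_0^\infty(1-\phi(t))t^{-2}\,dt$. As $d$ is even, $\prod_a\phi_a\le\frac1d\sum_a\phi_a^d$, and (\ref{ks}) follows.

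Now $\|\sum_a\xi_{a1}\|=d^{1/p'}$. Counting the entries which are hit exactly once gives $\Ex\|\sum_l\xi_{al}\|\ge d(1-1/d)^{d-1}\ge d/3$. Hence $\|V\|\,d^{1/p'}\ge d/6$, that is, $\|V\|\ge\Lambda_j/6$. \fine

Let $(\la,v)$ be a valuated ordinal. In $\omega$ stages we define {\em terms} $\gamma$, each with a finite-dimensional space $E_\gamma$ and a finite {\em support} $[\gamma]\subseteq\la$. A vector $x$ in an $\ell_1$-sum of spaces $E_\gamma$ is {\em finite} if almost all of its components $x(\gamma)$ vanish. It is {\em rational} if it is finite and all its coordinates are rational. For finite $x$ put $[x]=\bigcup\{[\gamma]:x(\gamma)\ne0\}$.
\begin{enumerate}
\item[(0)] A {\em marker} is a pair $\gamma=(s,m)$ with $s\in[\la]^{<\omega}$ and {\em colour} $m\in\omega$. Its support is $s$, and $E_\gamma=\R e_{s,m}$ with $\|e_{s,m}\|=1$.
\item[(1)] A {\em cell} is a sequence $g=(j_1,B_1,\dots,j_n,B_n)$, where $j_k\ge1$ and $B_k=(x_{kb})_b$ is an $N_{j_k}$-tuple of rational vectors of norm at most $2$ over terms of earlier stages. The terms at which some $x_{kb}$ does not vanish are the {\em constituents} of $g$. We put $[g]=\bigcup_{k,b}[x_{kb}]$ and
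$$E_g=C_{j_1}\oplus_\infty\dots\oplus_\infty C_{j_n},$$
and write $r_{gkb}$ for the vector $r_b$ of the $k$-th summand.
\end{enumerate}
An embedding $\sigma\in\Emb(s)$ acts injectively on the terms with support in $s$, and isometrically on the vectors over them. It sends $(t,m)$ to $(\sigma t,m)$, moves the component of a vector at $\gamma$ to $\sigma\gamma$, and acts on cells entry by entry. The image of an object under an embedding is a {\em copy} of it.

Being a copy is an equivalence relation on the initial segments $(j_1,B_1,\dots,j_k,B_k)$ of cells, $1\le k<n$. It has countably many classes, since there are only countably many terms with a given support, and countably many finite valuated orders up to isomorphism. Fix an injection $c$ from these classes into the positive even integers. A cell is {\em special} if $j_1$ is odd and
$$j_{k+1}=c(j_1,B_1,\dots,j_k,B_k)\qquad(1\le k<n).$$
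So for special cells $g$ and $g'=(j_1',B_1',\dots,j_n',B_n')$ we have:
\begin{equation}\label{code}
\begin{array}{l}
\text{if $j'_l=j_k$, then $l=k$ and $(j_1',B_1',\dots,j'_{k-1},B'_{k-1})$}\\
\text{is a copy of $(j_1,B_1,\dots,j_{k-1},B_{k-1})$.}
\end{array}
\end{equation}
Let $\Gamma$ be the smallest set containing all markers and all special cells with constituents in $\Gamma$. It is closed under copies and has size $|\la|$. Now we define
\begin{enumerate}
\item $Z=\big(\bigoplus_{\gamma\in\Gamma}E_\gamma\big)_{\ell_1}$,
\item $Z^0$, the closed span of the $e_{s,0}$, and $S$, the closed span of all $r_{gkb}$,
\item $U:S\to Z$ by $Ur_{gkb}=x_{kb}/(10\Lambda_{j_k})$, and $R=(1-U)S$,
\item $X=X(\la,v)=Z/\overline{Z^0+R}$, with quotient map $q:Z\to X$.
\end{enumerate}
The subspace $Z^0$ only reserves room for Section~\ref{ext}. We write $z|\Delta$ for the restriction of $z\in Z$ to $\Delta\subseteq\Gamma$, and $Z(\Delta)$ for the space of all $z$ with $z=z|\Delta$.

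Clearly $\|U\|\le n\eps$. If $z^0\in Z^0$, $z^1\in S$ and $\|z-z^0-z^1\|\le\|z\|$, then $\|z^1\|\le2\|z\|$ and $qz=q(z-z^0-z^1)+qUz^1$. Hence
\begin{equation}\label{dist}
\|qz\|\le\dist(z,Z^0+S)+2n\eps\|z\|\qquad(z\in Z).
\end{equation}
Applying the Hahn--Banach theorem cell by cell, by recursion on the stages, we also see:
\begin{equation}\label{hb}
\begin{array}{l}
\text{each functional on the closed span of the $e_{s,m}$ extends,}\\
\text{with the same norm, to a functional on $Z$ vanishing on $R$.}
\end{array}
\end{equation}
So $q$ is isometric on the closed span of the $e_{s,m}$ with $m\ge1$, and $X$ has density $|\la|$.

For a bounded set or sequence in $X$ let $\chi$ be the infimum of all $\rho$ such that finitely many balls of radius $\rho$ cover it. For an operator $T$ let $\chi(T)$ be the value of $\chi$ at the image of the unit ball. This is a seminorm which vanishes exactly on the compact operators. For $A\subseteq\la$ let $Z_A=Z(\{\gamma:[\gamma]\subseteq A\})$, and let $D_A$ be the set of rational vectors in its unit ball. An operator $T:Z_A\to X$ is {\em admissible} if $Tr_{gkb}=TUr_{gkb}$ whenever $[g]\subseteq A$.

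If $s$ is finite and $\nu\in\ell_1(\Emb(s))$, put $\nu z=\sum_\sigma\nu(\sigma)\sigma z$ for $z\in Z_s$. Embeddings commute with $U$, so $q\nu:Z_s\to X$ is admissible, of norm at most $\|\nu\|$. The vectors $q\nu e_{s,m}$ $(m\ge1)$ have mutual distances $2\|\nu\|$, and thus
\begin{equation}\label{chi}
\chi(q\nu)=\|\nu\|.
\end{equation}
For $\mu\in M$ the maps $\mu_s:Z_s\to Z$ are compatible by (\ref{coh}). They define an operator on $Z$ which leaves $Z^0$ and $R$ invariant, hence an operator on $X$, which we also call $\mu$. In this way $M$ becomes, isometrically, a unital subalgebra of $\mathcal L(X)$.

\begin{theorem}\label{rep}
Let $(\la,v)$ be a valuated ordinal and $X=X(\la,v)$. For every admissible $T:Z\to X$ there is a unique $\mu\in M(\la,v)$ such that $T-\mu q$ is compact. In particular
$$\mathcal L(X)=M(\la,v)\oplus\mathcal K(X).$$
The same holds in every generic extension, with $M(\la,v)$ computed there.
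\end{theorem}

Terms are finite objects. So in a generic extension the same $\la,v,c$ give the same $\Gamma$, and the space constructed there is the completion of $X$. Thus the last sentence follows from the others.

A {\em lift} of a sequence $(t_i)$ in $X$ is a sequence $(w_i)$ in $Z$ such that $(t_i-qw_i)$ is relatively compact. The heart of the matter is the following lemma. It says that an admissible operator treats a vector in nearly the same way as a marker added to it.

\begin{testlemma}\label{test}
Let $T:Z_A\to X$ be admissible with $\chi(T)<1$. For $i\in\omega$ let $s_i\subseteq A$ be finite, $x_i\in D_{s_i}$ and $e_i=e_{s_i,m_i}$. Assume that the $m_i\ge1$ are distinct and that $x_i$ vanishes at all markers of colour $m_i$. Put $a_i=x_i+e_i$. Let $(w_i)$ be a lift of $(Ta_i)$ with $\|w_i\|\le2$, and let $\nu_i(\sigma)$ be the coefficient of $\sigma e_i$ in $w_i$, for $\sigma\in\Emb(s_i)$. Then
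$$\chi\big((T-q\nu_i)a_i:\ i\in\omega\big)\le\delta.$$
\end{testlemma}

\Pf Let $\Pi_i$ be the set of copies of the marker $(s_i,m_i)$, and put $u_i=w_i-\nu_ia_i$. Then $\|\nu_i\|\le2$, $\|u_i\|\le6$, and both $u_i$ and $x_i$ vanish on $\Pi_i$. If the lemma fails, then $\chi(qu_i:i\in\omega)>\delta$, and passing to a subsequence we may assume $\|qu_i-qu_l\|>\delta$ for $i\ne l$. We will find a cell $g$ and an operator on $X$ whose composite with $T$ is too large on $E_g$.

\smallskip
{\em Step 1: Thinning out.} Rosenthal's lemma \cite[Chapter VII]{D} says that, given uniformly bounded positive measures and disjoint sets $\Pi_i$, there is a subsequence along which the $i$-th measure of $\bigcup_{l\ne i}\Pi_l$ is less than $\eps$. We apply it to the measures $\Delta\mapsto\|u_i|\Delta\|+\|x_i|\Delta\|$, which have mass at most $7$. Next let $\Gamma^j$ be the set of cells in $\Gamma$ with first entry $j$. Each of our measures is less than $\eps$ on $\Gamma^j$ for one of the first $8/\eps$ odd numbers $j$. So we may assume that, with $\Pi=\bigcup_i\Pi_i$ and a fixed odd $j_1$,
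\begin{equation}\label{mass}
\|u_i|\Pi\|+\|x_i|\Pi\|<\eps,\qquad\|u_i|\Gamma^{j_1}\|+\|x_i|\Gamma^{j_1}\|<\eps\qquad\text{for all }i.
\end{equation}
The sets $\Pi$ and $\Gamma^{j_1}$ are closed under copies, so the bounds for $x_i$ also hold for all its copies.

Delete from $u_i$ its components in $\Pi\cup\Gamma^{j_1}$, pass to a subsequence which converges in each coordinate, and apply the gliding hump argument. We obtain pairwise disjoint finite sets $\Delta_*,\Delta_0,\Delta_1,\dots$ outside $\Pi\cup\Gamma^{j_1}$ and vectors $u\in Z(\Delta_*)$, $u_i'\in Z(\Delta_i)$ with
\begin{equation}\label{hump}
\|u_i-u-u_i'\|<3\eps,\qquad\|u_i'\|\le6.
\end{equation}
Then $\|qu_i'\|>\delta/2-3\eps$ for all but at most one $i$, which we discard. By (\ref{dist}) we have $\dist(u_i',Z^0+S)>\delta/3$. So there are $h_i\in Z^*$ of norm at most $1$ which vanish on $Z^0+S$ and satisfy $h_i(u_i')=\delta/3$. Since $Z^0+S$ is invariant under restriction to $\Delta_i$, we may assume that $h_i$ vanishes on $E_\gamma$ for $\gamma\notin\Delta_i$.

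Finally choose a finite set $\Delta\supseteq\Delta_*$, closed under taking constituents, such that
\begin{equation}\label{net}
\dist(Tz,qZ(\Delta))<1\ \ (\|z\|\le1),\qquad\dist(Ta_i-qw_i,qZ(\Delta))<\eps\ \ (i\in\omega).
\end{equation}
This is possible because $\chi(T)<1$ and $(w_i)$ is a lift. Discarding finitely many $i$, we may assume that $\Delta$ meets no $\Delta_i$ and no $\Pi_i$.

\smallskip
{\em Step 2: The cell.} Let $I_1$ consist of the first $N_{j_1}$ indices and put $B_1=(a_i)_{i\in I_1}$. Let $j_2=c(j_1,B_1)$, let $I_2$ consist of the next $N_{j_2}$ indices, put $B_2=(a_i)_{i\in I_2}$, and so on. This gives a cell $g=(j_1,B_1,\dots,j_n,B_n)\in\Gamma$ with $[g]\subseteq A$. The $j_k$ are distinct by (\ref{code}). Put $I=I_1\cup\dots\cup I_n$ and
$$W=W_{j_1}\oplus_1\dots\oplus_1W_{j_n}.$$
Let $(y_i)_{i\in I_k}$ be the tuple $y^{j_k}$ of Lemma~\ref{primes}(ii), placed in the $k$-th summand. By Lemma~\ref{primes}(i), an $N_j$-tuple $y$ in $W$ with entries of norm at most $\rho$ satisfies
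\begin{equation}\label{cost}
|y|_j\le n\eps\rho\ \text{ if }j\notin\{j_1,\dots,j_n\},\qquad|y|_j\le2\rho\ \text{ for all }j.
\end{equation}

\smallskip
{\em Step 3: An operator into $W$.} Let $H_0z=\sum_{i\in I}h_i(z)y_i$. Define $H_1:Z\to W$ by
$$H_1(\sigma e_i)=-H_0(\sigma x_i)\qquad(i\in I,\ \sigma\in\Emb(s_i))$$
and $H_1=0$ on all other summands. The operators $H_0,H_1$ have norm at most $1$ and live on disjoint sets of summands. So $H=H_0+H_1$ has norm at most $1$. It vanishes on $Z^0+S$ and on $Z(\Delta)$. Moreover $H\sigma a_i=H_1\sigma x_i$ for $i\in I$, so $\|H\sigma a_i\|<\eps$ by (\ref{mass}).

We correct $H$ to an operator $F=H+J$ which vanishes on $R$, defining $J$ on each $E_\gamma$ by recursion on the stages. On markers $J=0$. Let $g'=(j_1',B_1',\dots,j_n',B_n')\in\Gamma$. On the $k$-th summand of $E_{g'}$ let $J$ be an operator of least norm with $Jr_{g'kb}=FUr_{g'kb}$ for all $b$. Thus
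$$\|J|E_{g'}\|\le\frac1{10}\sum_{k=1}^n|FB_k'|_{j_k'}.$$
We show by induction that
\begin{equation}\label{J}
\|J|E_{g'}\|\le1\ \text{ for all }g',\qquad\|J|E_{g'}\|\le n^2\eps\ \text{ for }g'\notin\Gamma^{j_1}.
\end{equation}
First note that if (\ref{J}) holds at the cells involved in a copy $\sigma a_i$ with $i\in I$, then by (\ref{mass})
\begin{equation}\label{small}
\|F\sigma a_i\|\le\|H\sigma a_i\|+\|J\sigma x_i\|\le\eps+\eps+n^2\eps\le2n^2\eps.
\end{equation}
Assume (\ref{J}) for the constituents of $g'$. Then all entries of the tuples $FB_k'$ have norm at most $4$. If $j_1'\ne j_1$, then by (\ref{code}) no $j_k'$ lies in $\{j_1,\dots,j_n\}$, and (\ref{cost}) gives $\|J|E_{g'}\|\le\frac1{10}n\cdot4n\eps\le n^2\eps$.

Otherwise let $l$ be the largest index with $j_l'=j_l$. By (\ref{code}), for $k<l$ the entries of $B_k'$ are copies of vectors $a_i$ $(i\in I)$, so (\ref{small}) applies to them. For $k>l$ we have $j_k'\notin\{j_1,\dots,j_n\}$. Using (\ref{cost}) for $k<l$, $k=l$ and $k>l$ in turn, we get
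$$\|J|E_{g'}\|\le\tfrac1{10}\big(n\cdot4n^2\eps+8+n\cdot4n\eps\big)<1.$$
This proves (\ref{J}), and with it (\ref{small}) for all $i\in I$ and $\sigma\in\Emb(s_i)$.

So $\|F\|\le2$, and $F$ vanishes on $Z^0+R$. Hence $F=\widetilde Fq$ for an operator $\widetilde F:X\to W$ of norm at most $2$. Since $\Delta$ is closed under constituents, induction shows that $F$ vanishes on $Z(\Delta)$. Therefore $\|\widetilde FT\|\le2$ by (\ref{net}).

\smallskip
{\em Step 4: The contradiction.} For $i\in I$ we have $Hu_i'=\frac\delta3y_i$, and $Fu=0$. Thus
$$\widetilde FTa_i-\tfrac\delta3y_i=\widetilde F(Ta_i-qw_i)+F\nu_ia_i+F(u_i-u-u_i')+Ju_i'.$$
By (\ref{net}), (\ref{small}), (\ref{hump}) and (\ref{J}) this has norm at most $2\eps+4n^2\eps+6\eps+6n^2\eps<\delta/36$. Let $\pi_k:W\to W_{j_k}$ be the projection. Lemma~\ref{primes} gives
$$|\pi_k\widetilde FTB_k|_{j_k}\ge\frac\delta{18}-\frac\delta{36}=\frac\delta{36}.$$
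Since $T$ is admissible, it maps $r_{gkb}$ to the $b$-th entry of $TB_k$ divided by $10\Lambda_{j_k}$. So $\pi_k\widetilde FT$ has norm at least $\delta/360$ on the $k$-th summand of $E_g$. Choose unit vectors $z_k$ in this summand and $f_k\in W_{j_k}^*$ which witness this. For all signs $\epsilon_k$ both $\sum_k\epsilon_kz_k\in E_g$ and $\sum_k\epsilon_kf_k\pi_k\in W^*$ have norm $1$. Averaging over the signs we obtain
$$2\ge\|\widetilde FT\|\ge\sum_{k=1}^nf_k(\pi_k\widetilde FTz_k)\ge\frac{n\delta}{360}>2,$$
a contradiction. \fine

\Pf {\sl (of Theorem~\ref{rep})} If $\chi(T)<1$, then every sequence in the closure of the image of the unit ball under $T$ has a lift consisting of finite vectors of norm at most $1$. All lifts chosen below are of this kind.

First let $s$ be finite and $T:Z_s\to X$ admissible with $\chi(T)<1$. We claim that
\begin{equation}\label{half}
\chi(T-q\nu)<1/2\quad\text{for some $\nu\in\ell_1(\Emb(s))$ with }\|\nu\|\le1.
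\end{equation}
Choose a lift $(b_m)_{m\ge1}$ of $(Te_{s,m})$, and let $\nu^m(\sigma)$ be the coefficient of $\sigma e_{s,m}$ in $b_m$. The Test Lemma with all $x_i=0$ gives
\begin{equation}\label{one}
\chi\big((T-q\nu^m)e_{s,m}:m\ge1\big)\le\delta.
\end{equation}
Let $(x_i)$ be any sequence in $D_s$ and $(z_i)$ a lift of $(Tx_i)$. Call an increasing sequence $(m_i)$ of positive integers {\em fast} if $m_i$ exceeds the colours of all markers at which $x_i$ or $z_i$ does not vanish. For fast $(m_i)$ the Test Lemma with $w_i=z_i+b_{m_i}$, together with (\ref{one}), gives
\begin{equation}\label{two}
\chi\big((T-q\nu^{m_i})x_i:i\in\omega\big)\le2\delta.
\end{equation}

There is an $i$ such that $\|\nu^i-\nu^m\|\le4\delta$ for infinitely many $m$. Otherwise take $x_i=e_{s,i}$ $(i\ge1)$ and a fast sequence with $\|\nu^i-\nu^{m_i}\|>4\delta$. By (\ref{one}) and (\ref{two}) the sequence $q(\nu^i-\nu^{m_i})e_{s,i}$ has $\chi\le3\delta$. But its terms have mutual distances greater than $8\delta$, which is impossible. Let $\nu=\nu^i$ for such an $i$. Now let $(x_l)$ enumerate the countable set $D_s$, and choose a fast sequence with $\|\nu-\nu^{m_l}\|\le4\delta$. Then (\ref{two}) gives $\chi(T-q\nu)\le6\delta$, and (\ref{half}) follows.

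Apply (\ref{half}) again to $2(T-q\nu)$, and continue. Summing a geometric series and rescaling, we find for every admissible $T:Z_s\to X$ some $\nu$ such that $T-q\nu$ is compact. By (\ref{chi}) it is unique and $\|\nu\|=\chi(T)$.

Now let $T:Z\to X$ be admissible, and let $\mu_s$ belong in this way to $T|Z_s$. Then $\|\mu_s\|\le\|T\|$, and (\ref{coh}) holds by uniqueness. So $\mu=(\mu_s)\in M$, and it is the only candidate. Replacing $T$ by $T-\mu q$, we may assume that $T$ is compact on each $Z_s$ with $s$ finite, and must show that it is compact.

If it is not, scale it so that $1/2<\chi(T)<1$. Choose $x_i\in D_\la$ with $\|Tx_i-Tx_l\|>1/2$ for $i\ne l$, and put $s_i=[x_i]$. Let $t_i$ be a cluster point of the sequence $(Te_{s_i,m})_m$, and choose lifts $(z_i)$ of $(Tx_i)$ and $(b_i)$ of $(t_i)$. Choose increasing $m_i\ge1$, exceeding the colours of the markers involved in $x_i,z_i,b_i$, such that $e_i=e_{s_i,m_i}$ satisfies $\|Te_i-t_i\|\to0$. Apply the Test Lemma to $x_i+e_i$ with $w_i=z_i+b_i$, and to $e_i$ with $w_i=b_i$. In both cases $\nu_i=0$. Hence $\chi(Tx_i:i\in\omega)\le2\delta<1/4$, contrary to the choice of the $x_i$. \fine

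Let $P$ be a projection on $X$ in any generic extension. By Theorems~\ref{rep} and~\ref{ordinals}(i) one of $P$, $1-P$ is compact, and a compact projection has finite rank. Taking for instance $v=0$ we get

\begin{corollary}\label{indec}
For every infinite cardinal $\la$ there is an absolutely indecomposable Banach space of density $\la$.
\end{corollary}

Theorems~\ref{rep}, \ref{ordinals}(ii) and~\ref{barrier} together characterize $\ko$.

\begin{corollary}\label{kappaomega}
For an infinite cardinal $\la$ the following are equivalent.
\begin{enumerate}
\item There is a Banach space $X$ of density $\la$ with $\mathcal L(X)=\R\oplus\mathcal K(X)$ in every generic extension.
\item $\la<\ko$.
\end{enumerate}
\end{corollary}

\section{Extension to prescribed subspaces}\label{ext}

We now use the room reserved in $Z^0\cong\ell_1(\la)$. Let $L$ be any Banach space of density at most $|\la|$, and choose a metric quotient map $\varphi:Z^0\to L$. Put
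$$X_L=Z/\overline{\ker\varphi+R},$$
with quotient map $q_L$. By (\ref{hb}) the space $L=Z^0/\ker\varphi$ sits isometrically in $X_L$. It is the kernel of the quotient map $Q:X_L\to X$ given by $q=Qq_L$. The density of $X_L$ is $|\la|$. This description remains valid for the completions, so the next two lemmas hold in every generic extension.

\begin{lemma}\label{proj}
If $P$ is a projection on $X_L$, then $QP$ or $Q(1-P)$ is compact.
\end{lemma}

\Pf For $T\in\mathcal L(X_L)$ the operator $QTq_L$ is admissible. By Theorem~\ref{rep} there is a unique $\mu_T\in M$ such that $QT-\mu_TQ$ is compact. By uniqueness $T\mapsto\mu_T$ is a unital homomorphism, so $\mu_P\in\{0,1\}$ by Theorem~\ref{ordinals}(i). \fine

It remains to control projections which almost map into $L$. The next lemma shows that such operators cannot reach an $\ell_1$-quotient of $L$.

\begin{lemma}\label{noell}
Let $T\in\mathcal L(X_L)$ with $QT$ compact. Let $(f_i)$ be a weak$^*$ null sequence in the unit ball of $X_L^*$ with $\sum_i|f_i(y)|\le\|y\|$ for all $y\in L$. Then $\|f_iT\|\to0$.
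\end{lemma}

\Pf Assume $\|T\|\le1$. If the lemma fails, then along a subsequence $f_i(Tq_Lz_i)>\theta>0$ with $z_i\in D_\la$. Let $j$ be odd and $N=N_j$. Since $QT$ is compact, there is a finite subset $\Phi$ of the image of the unit ball under $T$ such that each $Tx$ with $\|x\|\le1$ lies within $1/N$ of $\Phi+\{y\in L:\|y\|\le3\}$. Choose $N$ indices, renamed $1,\dots,N$, for which $|f_b|\le1/N$ on $\Phi$. Then
$$\sum_{b=1}^N|f_b(Tx)|\le1+3+1=5\qquad(\|x\|\le1).$$
There is a cell in $\Gamma$ which begins with $j$ and $(z_1,\dots,z_N)$; its other tuples can be taken to be zero. It yields $V:C_j\to X_L$ with $Vr_b=q_Lz_b$ and $\|V\|\le10\Lambda_j$. Put $\psi_b=f_bTV\in\ell_1(\Omega_j)$. The inequalities of Cauchy--Schwarz and Khintchine give
$$N\theta\le\sum_b\psi_b(r_b)\le\sqrt N\,\Big\|\Big(\sum_b\psi_b^2\Big)^{1/2}\Big\|_1\le\sqrt{3N}\ \Ex\Big\|\sum_b\pm\psi_b\Big\|_1\le50\sqrt{3N}\,\Lambda_j.$$
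This is false for large $j$, because $N_j/\Lambda_j^2\to\infty$. \fine

\section{Passing to arbitrary spaces without $\boldsymbol{c_0}$}

We can now describe all subspaces of absolutely indecomposable spaces.

\begin{theorem}\label{embed}
For an infinite-dimensional Banach space $Y$ of density $\la$ the following are equivalent.
\begin{enumerate}
\item $Y$ contains no isomorphic copy of $c_0$.
\item $Y$ embeds isometrically into an absolutely indecomposable Banach space of density $\la$.
\item $Y$ embeds isomorphically into an absolutely indecomposable Banach space.
\end{enumerate}
\end{theorem}

We will apply Section~\ref{ext} to a space $L\supseteq Y$ which is a well-founded substitute for a $C(K)$. Embed $Y$ isometrically into $C=C(K)$, where $K$ is the dual ball of $Y$ with the weak$^*$ topology, and fix a dense set $C^0\subseteq C$ of size $\la$. For a linear order $I$ consider the tree of all finite sequences
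$$t=((i_1,f_1),\dots,(i_k,f_k)),\qquad i_1>\dots>i_k\text{ in }I,\quad f_1,\dots,f_k\in C^0,$$
and put $Y_t=Y+\R f_1+\dots+\R f_k\subseteq C$. Let $Y(I)$ be the quotient of the $\ell_1$-sum of all $Y_t$ which identifies each $y\in Y_t$ with the same element of $Y_{t'}$, for every immediate successor $t'$ of $t$. Summation induces a contraction $Y(I)\to C$. So each $Y_t$, and in particular $Y=Y_\emptyset$, sits isometrically in $Y(I)$. This construction also commutes with completion in generic extensions.

\begin{lemma}\label{tree}
Let $I$ be well-ordered, and let $(y_i)$ be a bounded sequence in $Y(I)$ which is not relatively compact modulo $Y$. Then there are $\theta>0$ and $f_l\in Y(I)^*$ $(l\in\omega)$ with $\sum_l|f_l(y)|\le\|y\|$ for all $y$, and $\sup_if_l(y_i)>\theta$ for all $l$.
\end{lemma}

\Pf Put $A_\emptyset=Y(I)/Y$. For $t\ne\emptyset$ let $A_t$ be the quotient of $Y(I)$ by the closed span of those $Y_u$ for which $t$ is not an initial segment of $u$. The image of $Y_t$ in $A_t$ has dimension at most $1$. The quotient of $A_t$ by this image is the $\ell_1$-sum of the $A_{t'}$, where $t'$ runs through the immediate successors of $t$.

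The tree has no infinite branch, so there is a maximal $t$ such that the image of $(y_i)$ in $A_t$ is not relatively compact. Then its image in the $\ell_1$-sum of the $A_{t'}$ is not relatively compact, although each of its coordinates is. Hence there is $\theta>0$ such that outside any finite set of coordinates some $y_i$ has norm greater than $\theta$. So we can choose pairwise disjoint finite sets of coordinates and functionals $f_l$ of norm $1$ living on them, with $\sup_if_l(y_i)>\theta$. \fine

Suppose that $\la$ and $I$ are countable. We say that $I$ is {\em long} if the following holds. Whenever $E$ is a separable Banach space containing $Y(I)$ isometrically and $P$ is a projection on $E$ whose composite with $E\to E/Y$ is compact, then $P$ has finite rank.

\begin{lemma}\label{long}
If $Y$ does not contain $c_0$, then there is an infinite ordinal $\alpha<\la^+$ which the collapse $\mathrm{Col}(\omega,\la)$ forces to be long. It stays long in all further generic extensions.
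\end{lemma}

\Pf For each $k$ the tree of finite sequences in $Y$ which are $k$-equivalent to the unit vector basis of some $\ell_\infty^m$ is well-founded, and it stays so after forcing. A copy of the basis of $c_0$ in the completion of $Y$ could be perturbed into the dense set $Y$ and would give an infinite branch. So the completion does not contain $c_0$ either. The completion of $C$ is an AM-space with unit, hence again a space of continuous functions on a compact space by Kakutani's theorem. From now on we work in the extension by the collapse.

First we show that a countable order $I$ which is not well-ordered is long. Its tree has a branch which lists all of $C^0$, so $Y\subseteq C\subseteq Y(I)$ isometrically. Let $E$ and $P$ be as in the definition, and let $(z_i)$ be a normalized basic sequence in the range of $P$. A subsequence converges modulo $Y$. So suitable differences $z_i'=z_{k_{2i}}-z_{k_{2i+1}}$ form a seminormalized basic sequence whose distances from $Y$ tend to $0$ as fast as we wish. By the principle of small perturbations there are $y_i\in Y$ such that both $(y_i)$ and $(Py_i)$ are equivalent to $(z_i')$. It follows that the range of $P$ does not contain $c_0$. It also follows that, if $P$ has infinite rank, then $P|C$ is an isomorphism on some infinite-dimensional subspace. But by Pe\l czy\'nski's theorem \cite[\S 5.5]{AK} every operator from a $C(K)$ into a space without $c_0$ is strictly singular. So $P$ has finite rank.

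The set of linear orders on $\omega$ which are not long is $\Sigma^1_1$ in a real coding $Y\subseteq C$ and $C^0$. Indeed, membership asserts the existence of reals coding the space $E$, the isometric embedding of $Y(I)$ and the operator $P$ on countable dense sets. The requirements on these reals, including compactness and infinite rank, are Borel. We have just seen that this set consists of well-orders. By the boundedness lemma \cite[Chapter 25]{J}, the order types in a $\Sigma^1_1$ set of well-orders are bounded below $\omega_1$, which is $\la^+$ of the ground model. So some infinite $\alpha<\la^+$ is long. The collapse is homogeneous, so this is forced by every condition. Being long is a $\Pi^1_1$ property, and thus persists in further extensions by Mostowski's absoluteness theorem. \fine

\Pf {\sl (of Theorem~\ref{embed})} Clearly (ii) implies (iii). If a space contains $c_0$, then after collapsing its density it is separable and still contains $c_0$. By Sobczyk's theorem \cite[\S 2.5]{AK} this copy is complemented, and $c_0\cong c_0\oplus c_0$. So (iii) implies (i).

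Assume (i). Take $\alpha$ from Lemma~\ref{long}, put $L=Y(\alpha)$, and form $X_L$ over the valuated ordinal $(\la,0)$. Then $Y\subseteq L\subseteq X_L$ isometrically, and $X_L$ has density $\la$. Suppose that $X_L$ decomposes in $\bV[G]$. The decomposition extends to the completion in $\bV[G][G']=\bV[G'][G]$, where $G'$ is generic over $\bV[G]$ for $\mathrm{Col}(\omega,\la)$. We work in this model, where $X_L$ is separable and $\alpha$ is long. By Lemma~\ref{proj} there is a projection $P$ of infinite rank with $QP$ compact. Since $\alpha$ is long, $P$ is not compact modulo $Y$.

So there are $x_k$ in the unit ball and $\rho>0$ such that $(QPx_k)$ converges while the $Px_k$ have mutual distances at least $\rho$ modulo $Y$. Choose inductively $x_i'=x_{k_i}-x_{l_i}$ with $k_i,l_i\ge i$ such that the $Px_i'$ have mutual distances at least $\rho/2$ modulo $Y$. This is possible because, once $k_i$ is fixed, each earlier term excludes at most one value of $l_i$. As $QPx_i'\to0$, there are $y_i\in L$ with $\|Px_i'-y_i\|\to0$. Lemma~\ref{tree} applies to $(y_i)$ and gives $\theta>0$, functionals $f_l$ and indices $i(l)$ with $f_l(y_{i(l)})>\theta$. Since $f_l\to0$ pointwise on $L$, we have $i(l)\to\infty$.

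Extend the $f_l$ to $X_L$ with norm at most $1$. By separability we may assume that they converge weak$^*$ to some $f$, which vanishes on $L$. Lemma~\ref{noell}, applied to $(f_l-f)/2$, gives $\|(f_l-f)P\|\to0$. On the other hand
$$\liminf_l\,(f_l-f)(Px'_{i(l)})=\liminf_lf_l(y_{i(l)})\ge\theta.$$
This contradiction shows that $X_L$ is absolutely indecomposable. \fine

\end{document}
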